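\documentclass{IEEEtran}
\usepackage{amsmath,amsthm,amssymb}
\renewcommand\ge{\geqslant}\renewcommand\le{\leqslant}
\newcommand\eqdef{\stackrel{\mathrm{def}}{=}}
\newcommand\E{\mathbb E}
\newcommand\giv{\,|\,}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\begin{document}
\title{Four-cycle inequalities for secret sharing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Information inequalities bound the size of shares in secret sharing,
usually for one specially built access structure at a time. We prove a
non-linear inequality which applies to every bipartite graph. For a
biregular graph let $\gamma$ be the probability that a random walk of three
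steps ends at a neighbor of its starting point. Every scheme sharing one
bit on the graph has a share of entropy $\Omega(\gamma^{-1/3})$. The scheme
need not be linear, and it may err and leak by a small constant amount. It
follows that a biregular graph with short shares is, apart from a small
fraction of its edges, a union of dense blocks with small overlap. This is a
robust form of the Brickell--Davenport characterization of ideal bipartite
graphs. It also follows that every bipartite $d$-regular graph without
four-cycles needs shares of $\Omega(d^{1/3})$ bits, and that almost all
bipartite graphs of density $n^{-a}$, $0<a<1$, need shares of polynomial
length. A bipartite graph without a fixed biclique has subpolynomial shares
exactly when its degeneracy is subpolynomial. The proof uses a variant of
the book extension whose pages are generated by a differentially private
mechanism.

\noindent{\bf Classification numbers:} 05C35, 68P27, 94A17, 94A62
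\end{abstract}

\section{Introduction}\label{sec:intro}

A secret sharing scheme on a graph hands a share to every vertex. The two
ends of an edge can recover the secret, while an independent set learns
nothing about it. Every information inequality restricts how short the
shares can be, and this is one of the main reasons to look for new
inequalities. The method of Zhang and Yeung \cite{zhang-yeung} finds them by
adding auxiliary random variables. In the {\em book extension} of Csirmaz
\cite{book}, many conditionally independent copies, the pages, are attached
to a common spine.

Which graphs have short shares? Brickell and Davenport
\cite{brickell-davenport} settled the extreme case: a connected graph has a
scheme whose shares are no longer than the secret if and only if it is
complete multipartite. Much less is known when longer shares are allowed.
On $n$ vertices $O(n/\log n)$ bits always suffice \cite{erdos-pyber}. The
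published lower bounds for unrestricted schemes that we know of are at most
logarithmic in $n$, and they concern special graphs
\cite{blundo,cube,csirmaz-ligeti,dijk}. For {\em linear} schemes Beimel,
G\'al and Paterson \cite{bgp} obtained polynomial bounds from graphs without
short cycles. Non-linear schemes, however, can be far more efficient than
linear ones. If only non-adjacent pairs must be kept ignorant, then every
graph has polylogarithmic shares \cite{cds}, although linear schemes need
polynomial ones \cite{bfmp}. Even with full privacy, almost all graphs have
shares of $n^{o(1)}$ bits \cite{beimel-farras}.

We give a necessary condition for short shares which holds for all schemes
on all bipartite graphs: the graph must be rich in four-cycles. For a
biregular graph it reads
$$
   h_U\,(h_V+\ell)^2\ \ge\ \frac{\ell^2}{40000\,\gamma}.
$$
Here $\ell$ is the entropy of the secret, $h_U$ and $h_V$ are the average
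share entropies in the two classes, and $\gamma$ is the probability that a
random walk of three steps can be closed by a fourth. The value $\gamma=1$
characterizes disjoint unions of complete bipartite graphs, which is the
Brickell--Davenport case.

The proof extends the scheme by a sequence of pages. Each page is a noisy
guess at one share in $V$, computed from the shares in $U$. It tells
something new about many shares in $U$, but it hardly depends on any single
one, so the secret stays hidden for a long time. The pages are drawn by the
exponential mechanism of McSherry and Talwar \cite{mcsherry-talwar}. Their
leakage is estimated by relative entropy, as is customary in differential
privacy \cite{cesar-rogers,drv}. Bounding the number of informative private
queries by an entropy potential is also the idea behind private
multiplicative weights \cite{hardt-rothblum}.

The inequality has two limitations. It says nothing about dense graphs.
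Also, it is not homogeneous: the ratio of share size to secret size which it
guarantees is of order $(\gamma\ell)^{-1/3}$. Thus it does not bound the
information ratio when arbitrarily long secrets are allowed.

Section \ref{sec:defs} fixes the notation, and Section \ref{sec:book}
introduces private books. Section \ref{sec:ineq} states the inequality and
derives its consequences. The inequality is proved in Section
\ref{sec:proof}.

\section{Definitions and notation}\label{sec:defs}

Random variables take finitely many values, and logarithms are natural
unless a base is shown. Entropy, mutual information and relative entropy are
denoted by $H$, $I$ and $D$. Juxtaposed variables are taken jointly, and
$Z_{<j}$ stands for $Z_1\dots Z_{j-1}$.

\subsection{Blocks}

Throughout, $G$ is a bipartite graph with classes $U$, $V$ and non-empty
edge set $E$. The neighborhood of the vertex $x$ is $N(x)$. The {\em block}
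of the edge $e=uv$ is the subgraph induced on $N(u)\cup N(v)$, and $b(e)$ is
the number of edges in this block. Counting closed walks of length four in
two ways gives
\begin{equation}\label{eq:count}
   \sum_{e\in E} b(e)=\sum_{v,v'\in V}|N(v)\cap N(v')|^2 .
\end{equation}
The graph is {\em $(q,r)$-regular} if all degrees in $V$ are $q$ and all
degrees in $U$ are $r$. In this case $|E|=q|V|=r|U|$, and we put
$$
   \gamma(e)\eqdef\frac{b(e)}{qr},\qquad
   \gamma(G)\eqdef\frac1{|E|}\sum_{e\in E}\gamma(e).
$$
Thus $\gamma(e)$ is the density of the block of $e$, and $\gamma(G)$ is the
probability described in the Introduction. The {\em degeneracy} of a graph
is the largest minimum degree of its induced subgraphs.

\subsection{Schemes}

\begin{definition}[Scheme]\label{def:scheme}
Let the secret $s$ be uniform on a set $\Sigma$ of $\nu\ge2$ elements, and
let $\ell=\log\nu$. Random variables $\langle\xi_x:x\in U\cup V\rangle$,
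jointly distributed with $s$, form a {\em scheme on $G$} if

\noindent\textup{(i)} for each edge $uv$ there is a $\Sigma$-valued function
$\rho_{uv}$ such that $\Pr[\rho_{uv}(\xi_u,\xi_v)\ne s]\le 1/40$;

\noindent\textup{(ii)} $I(s;\xi_A)\le\ell/40$ for each independent set $A$,
where $\xi_A=\langle\xi_x:x\in A\rangle$.

\noindent
The {\em size} of the scheme is $K=\ell+\max_x H(\xi_x)$. For a set $W$ of
vertices, $h_W$ is the average of $H(\xi_x)$ over $x\in W$.
\end{definition}

Perfect schemes are those where the error in (i) and the leakage in (ii) are
zero. For them the uniformity of $s$ is no restriction, as changing the
distribution of the secret keeps the scheme perfect and does not change the
distribution of any single share. A scheme on $G$ restricts to a scheme on
each induced subgraph.

The standard upper bound is the {\em star scheme}. Orient the edges, make
$\Sigma$ an abelian group, and choose independent uniform keys
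$t_x\in\Sigma$. The vertex $x$ receives $t_x$, and also $s+t_y$ for each
out-neighbor $y$. A graph of degeneracy $k$ has an orientation with
out-degrees at most $k$, so it has a perfect scheme of size at most
$(k+2)\ell$.

\subsection{A lemma on exponential weights}

Let $\pi$ be a positive distribution on a finite set, and $f$ be a real
function on the same set. The distribution proportional to $\pi e^f$ is
denoted by $\pi_f$. The following facts are well known.

\begin{lemma}\label{lemma:weights}
{\rm a)} For every point $w$ we have $\E_{\pi_f}f\ge f(w)+\log\pi(w)$.

\noindent{\rm b)} If the values of $f-f'$ lie in an interval of length
$\delta$, then $D(\pi_f\Vert\pi_{f'})\le\delta^2/8$.

\noindent{\rm c)} Let $\xi$, $Y$, $Z$ be random variables and $\psi$ be a
real function such that $\E[e^{\psi(y,\xi,z)}\giv Z=z]\le1$ for all $y$ and
$z$. Then $I(\xi;Y\giv Z)\ge\E\,\psi(Y,\xi,Z)$.
\end{lemma}
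\begin{proof}
For a) note that
$\E_{\pi_f}f=D(\pi_f\Vert\pi)+\log\sum_{w'}\pi(w')e^{f(w')}$. The first term
is non-negative, and the sum is at least its term at $w$.

For b) let $\Delta=f-f'$. The relative entropy equals
$\E_{\pi_f}\Delta+\log\E_{\pi_f}e^{-\Delta}$, which is at most $\delta^2/8$
by Hoeffding's lemma \cite{hoeffding}.

For c), Jensen's inequality gives
\begin{align*}
  \E\psi-I(\xi;Y\giv Z)
   &=\E\log\frac{e^{\psi}\,p(\xi\giv Z)}{p(\xi\giv YZ)}\\
   &\le\log\sum_{x,y,z}p(y,z)\,p(x\giv z)\,e^{\psi(y,x,z)}\le0 .
   \qedhere
\end{align*}
\end{proof}

\section{Private book extension}\label{sec:book}

Fix a scheme on $G$. The spine of our book is $\xi_U$. A page belongs to a
vertex $v\in V$, and its value is a {\em candidate} $w=\langle
y,\sigma\rangle$, where $y$ is in the support of $\xi_v$ and
$\sigma\in\Sigma$. A neighbor $u$ of $v$ {\em confirms} the candidate if
$\rho_{uv}(\xi_u,y)=\sigma$. The page favors candidates which are confirmed
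by many neighbors, and gives more weight to those confirmations which could
not be predicted from the earlier pages.

\begin{definition}[Private book]\label{def:book}
Let $\beta>0$, let $v_1,\dots,v_M$ be a sequence of not necessarily distinct
vertices in $V$, and let $T_j\subseteq N(v_j)$. The {\em pages}
$Z_1,\dots,Z_M$ are defined recursively. For a candidate $w=\langle
y,\sigma\rangle$ of $v_j$, a vertex $u\in T_j$, and a value $z$ of $Z_{<j}$
put
\begin{align*}
  \pi_j(w)&=\Pr[\xi_{v_j}=y]/\nu,\\
  g_{ju}(w,z)&=\max\big\{1/\nu,\
       \Pr[\rho_{uv_j}(\xi_u,y)=\sigma\giv Z_{<j}=z]\big\},\\
  \psi_{ju}(w,x,z)&=\log\Big(\frac12+
       \frac{\mathbf 1[\rho_{uv_j}(x,y)=\sigma]}{2\,g_{ju}(w,z)}\Big).
\end{align*}
Given the secret, all shares, and the earlier pages, $Z_j$ takes the value
$w$ with probability proportional to
\begin{equation}\label{eq:page}
   \pi_j(w)\,\exp\Big(\beta\sum_{u\in T_j}\psi_{ju}(w,\xi_u,Z_{<j})\Big).
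\end{equation}
\end{definition}

Every candidate has positive probability in (\ref{eq:page}), so the
conditional probabilities above are defined for all $z$. We call $\psi_{ju}$
the {\em score}. The first proposition says that a high score forces the
page to carry new information.

\begin{proposition}\label{prop:useful}
For each $u\in T_j$,
$$
  I(\xi_u;Z_j\giv Z_{<j})\ge\E\,\psi_{ju}(Z_j,\xi_u,Z_{<j}).
$$
\end{proposition}
\begin{proof}
Fix $w$ and $z$. Given $Z_{<j}=z$, the expectation of the indicator in
$\psi_{ju}(w,\xi_u,z)$ is at most $g_{ju}(w,z)$. Hence the conditional
expectation of $\exp\psi_{ju}(w,\xi_u,z)$ is at most $1$, and Lemma
\ref{lemma:weights} c) applies.
\end{proof}

The second proposition says that the pages are of little help to a coalition
which already holds most of the shares they were computed from. It is
essential that the bound is quadratic in $\beta$.

\begin{proposition}\label{prop:private}
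For every set $A$ of vertices and every $j\le M$,
$$
  I(s;Z_{<j}\giv\xi_A)\le\frac{\beta^2\ell^2}2\sum_{i<j}|T_i-A|^2 .
$$
\end{proposition}
\begin{proof}
By the chain rule it suffices to bound $I(s;Z_i\giv\xi_AZ_{<i})$ by the
$i$-th term on the right. Let $P$ be the distribution (\ref{eq:page}) of the
$i$-th page. Let $Q$ be defined by the same formula, with the sum restricted
to $u\in T_i\cap A$. Then $Q$ is determined by $\xi_AZ_{<i}$, and therefore
$$
  I(s;Z_i\giv\xi_AZ_{<i})\le I(s\,\xi_U;Z_i\giv\xi_AZ_{<i})
  \le\E\,D(P\Vert Q).
$$
Scores lie between $-\log2$ and $\log((\nu+1)/2)$. This interval has length
$\log(\nu+1)\le2\ell$. Thus the difference between the exponents of $P$ and
$Q$ ranges in an interval of length at most $2\beta\ell\,|T_i-A|$, and Lemma
\ref{lemma:weights} b) gives the required bound.
\end{proof}

\section{Four-cycle inequalities}\label{sec:ineq}

From now on $C=40000$. The main result has a member for every choice of
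lists of neighbors.

\begin{theorem}[Four-cycle inequalities]\label{thm:main}
Let $W\subseteq V$ be non-empty, let $q\ge1$, and for each $v\in W$ let
$T(v)$ be a $q$-element subset of $N(v)$. Put
$$
   \kappa=\frac1{|W|^2}\sum_{v,v'\in W}|T(v')\cap N(v)|^2 .
$$
Every scheme on $G$ satisfies
\begin{equation}\label{eq:main}
   (h_W+\ell)^2\sum_{u\in U}H(\xi_u)\ \ge\ \frac{\ell^2q^3}{C\kappa}.
\end{equation}
\end{theorem}

The proof, given in Section \ref{sec:proof}, needs privacy only for the sets
$\{v\}\cup(U-N(v))$. In the terminology of \cite{abnp}, the bound therefore
holds for conditional disclosure of secrets which is robust on one side
only.

\begin{corollary}\label{cor:regular}
Every scheme on a $(q,r)$-regular graph satisfies
$$
   h_U\,(h_V+\ell)^2\ge\frac{\ell^2}{C\gamma(G)} .
$$
In particular, $K^3\ge\ell^2/(C\gamma(G))$.
\end{corollary}
\begin{proof}
Take $W=V$ and $T(v)=N(v)$. By (\ref{eq:count}) we have
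$\kappa=q^2r\gamma(G)/|V|$. Substitute this into (\ref{eq:main}), and use
$q|V|=r|U|$.
\end{proof}

If $G$ has no four-cycles, then $b(e)=q+r-1$ for every edge. For a
$d$-regular graph this gives $\gamma(G)<2/d$, and so
$$
   K\ge\big(\ell^2d/2C\big)^{1/3}.
$$
This covers the incidence graphs of all finite projective planes. These
graphs also show that for a one-bit secret Corollary \ref{cor:regular} is
tight up to the constant. Indeed, the star scheme with all edges oriented
towards $V$, and with the unused keys omitted, has $h_V=\ell$ and
$h_U=d\ell$.

Next let $G$ be $d$-regular with $n$ vertices in each class, and let
$\lambda$ be the second largest singular value of its biadjacency matrix.
The sum in (\ref{eq:count}) is the sum of the fourth powers of the singular
values, while the sum of their squares is $nd$. The former is thus at most
$d^4+\lambda^2nd$, and
$$
   \gamma(G)\le d/n+(\lambda/d)^2 .
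$$
Consequently every sparse bipartite graph with strong spectral expansion
needs long shares. The same holds for typical sparse bipartite graphs.

\begin{corollary}\label{cor:random}
Fix $0<a<1$. Let $|U|=|V|=n$, and include each edge independently with
probability $p=n^{-a}$. With probability tending to $1$, every scheme on the
resulting graph has
$$
   K^3\ge\frac{\ell^2\,n^{\min\{a,1-a\}}}{32\,C\log n}.
$$
\end{corollary}
\begin{proof}
The expectation of the sum in (\ref{eq:count}) is at most
$n^4p^4+3n^3p^2$. With probability tending to $1$ the sum exceeds this bound
by a factor of at most $\log n$, and all degrees are at least $np/2$. Apply
Theorem \ref{thm:main} with $W=V$ and $q=\lceil np/2\rceil$ to get
$$
   K^3\ge\frac{\ell^2\,n^4p^3}{8\,C\,(n^4p^4+3n^3p^2)\log n}.
$$
The claim follows from this.
\end{proof}

Read in the other direction, the inequalities describe the graphs which do
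have short shares. A biregular ideal graph is partitioned by its blocks, and
these blocks are complete. The next theorem shows what remains of this
structure when the shares are longer. All losses are polynomial in $K$, and
none depends on the degrees or on the number of vertices.

\begin{theorem}\label{thm:structure}
Suppose the $(q,r)$-regular graph $G$ has a scheme of size $K$. Let
$0<\alpha<1$ and $\eta=\alpha^3\ell^2/(8CK^3)$.

\noindent{\rm a)} Fewer than $\alpha|E|$ edges have $\gamma(e)<\eta$.

\noindent{\rm b)} There is a family of blocks which together contain all but
$2\alpha|E|$ edges, such that a vertex lies in at most
$1+\eta^{-1}\log(1/\alpha)$ of them on average.
\end{theorem}
\begin{proof}
Call an edge {\em thin} if $\gamma(e)<\eta$, and suppose that at least
$\alpha|E|$ edges are thin. Let $W$ consist of the vertices in $V$ with at
least $q'=\lceil\alpha q/2\rceil$ thin edges. The other vertices of $V$ carry
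at most $\alpha|E|/2$ thin edges, so $|W|\ge\alpha|V|/2$. For $v\in W$ let
$T(v)$ be the set of endpoints in $U$ of $q'$ thin edges at $v$. Then
$$
   \kappa\,|W|^2\le\sum_{v'\in W}\sum_{u\in T(v')}b(uv')<|W|\,q'\eta qr .
$$
Theorem \ref{thm:main} now gives
$$
   K^3|U|>\frac{\ell^2q'^2|W|}{C\eta qr}
   \ge\frac{\ell^2\alpha^3|U|}{8C\eta}=K^3|U|.
$$
This contradiction proves a).

For b) observe that the edge $e'$ is in the block of $e$ if and only if $e$
is in the block of $e'$. Hence an edge which is not thin lies in the blocks
of at least $\eta qr$ edges. Choose
$m=\lceil|E|\log(1/\alpha)/(\eta qr)\rceil$ edges uniformly and
independently. Their blocks miss a given non-thin edge with probability at
most $\alpha$, so for some choice they miss at most $\alpha|E|$ such edges.
A block has $q+r$ vertices, and $G$ has $|E|(q+r)/qr$ vertices. The average
vertex is therefore in $mqr/|E|$ of the chosen blocks. As $qr\le|E|$, this
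number is within the stated bound.
\end{proof}

If a fixed complete bipartite graph is excluded, then large blocks cannot be
dense. In this case regularity can be dropped at the cost of logarithmic
factors.

\begin{theorem}\label{thm:biclique}
Let the bipartite graph $G$ have $n$ vertices, degeneracy $k$, and a scheme
of size $K$.

\noindent{\rm a)} If $G$ has no four-cycles, then
$K^3\ge c\,\ell^2k/\log^2n$.

\noindent{\rm b)} If $G$ contains no $K_{t,t}$, then
$K^3\ge c_t\,\ell^2k^{1/t}/\log^2n$.

\noindent
Here $c>0$ is absolute, and $c_t>0$ depends only on $t$.
\end{theorem}
\begin{proof}
Passing to an induced subgraph, we may assume that all degrees are at least
$k$. Split the possible degrees into the $m=1+\lfloor\log_2n\rfloor$
intervals $[2^i,2^{i+1})$. For one of these intervals, say $[r,2r)$, the set
$U'$ of vertices in $U$ whose degree falls into it carries $e_1\ge|E|/m$
edges. We have $r>k/2$ and $e_1\ge r|U'|$.

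As $|E|\ge k|V|$, the vertices of $V$ with fewer than $k/(2m)$ neighbors in
$U'$ carry at most half of these $e_1$ edges. Classify the other vertices of
$V$ by the number of their neighbors in $U'$. For some interval $[q,2q)$
with $q>k/(4m)$, the corresponding class $V'$ carries
$$
   e_2\ge e_1/(2m)\ge r|U'|/(2m)
$$
edges to $U'$. Note that $|V'|\ge e_2/(2q)$.

Consider the subgraph induced on $U'\cup V'$, and let $\theta$ be the
largest number of edges in one of its blocks. Apply Theorem \ref{thm:main}
to this subgraph with $W=V'$ and arbitrary lists of size $q$. By
(\ref{eq:count}) we have $\kappa\le e_2\theta/|V'|^2$, and so
$$
  K^3\ge\frac{\ell^2q^3|V'|^2}{C\,|U'|\,e_2\theta}
  \ge\frac{\ell^2q\,e_2}{4C\,|U'|\,\theta}
  \ge\frac{\ell^2qr}{8Cm\,\theta}.
$$
The two classes of a block have fewer than $2q$ and $2r$ vertices,
respectively. Let $\mu=\min\{q,r\}>k/(4m)$. In case a) we have
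$\theta\le2q+2r\le4qr/\mu$. For case b) we use the theorem of K\H{o}v\'ari,
S\'os and Tur\'an \cite{kst}: a $K_{t,t}$-free bipartite graph with classes
of size $x\ge y$ has $O_t(xy^{1-1/t})$ edges. It gives
$\theta=O_t(qr\mu^{-1/t})$. Both statements follow.
\end{proof}

Together with the star scheme, Theorem \ref{thm:biclique} gives a
characterization. For fixed $t$, a sequence of $K_{t,t}$-free bipartite
graphs has schemes for a one-bit secret with shares of $n^{o(1)}$ bits if
and only if its degeneracy is $n^{o(1)}$.

We do not know whether the exponent $1/3$ is optimal when all shares have
the same length. The role of long secrets is also open.

\begin{problem}\label{problem:ratio}
Are there constants $c,c'>0$ such that $K/\ell\ge c\,\gamma(G)^{-c'}$ for
every scheme on every biregular graph, whatever the length of the secret?
\end{problem}

For each fixed $\varepsilon>0$, Corollary \ref{cor:regular} answers this
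affirmatively in the range $\ell\le\gamma(G)^{\varepsilon-1}$.

\section{Proof of the four-cycle inequalities}\label{sec:proof}

Consider a private book in which every $T_j$ has $q$ elements. Let
$$
   \Lambda_j\eqdef\sum_{i<j}|T_i\cap N(v_j)|^2,\qquad
   w_j^*\eqdef\langle\xi_{v_j},s\rangle .
$$
We call $w_j^*$ the {\em true candidate}. Two claims show that it has a high
score as long as $\Lambda_j$ is small.

\begin{claim}\label{claim:leak}
$I(s;\xi_{v_j}Z_{<j})\le\ell/40+\beta^2\ell^2\Lambda_j/2$.
\end{claim}
\begin{proof}
The set $A=\{v_j\}\cup(U-N(v_j))$ is independent, and
$T_i-A=T_i\cap N(v_j)$. As $v_j\in A$,
$$
   I(s;\xi_{v_j}Z_{<j})\le I(s;\xi_A)+I(s;Z_{<j}\giv\xi_A).
$$
Estimate the first term by Definition \ref{def:scheme} (ii), and the second
by Proposition \ref{prop:private}.
\end{proof}

\begin{claim}\label{claim:true}
For each $u\in T_j$,
$$
  \E\,\psi_{ju}(w_j^*,\xi_u,Z_{<j})\ge
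  \frac{3\ell}{20}-\frac{\beta^2\ell^2}4\Lambda_j .
$$
\end{claim}
\begin{proof}
Write $\psi$ for the score in the claim, and $g$ for
$g_{ju}(w_j^*,Z_{<j})$. If $u$ confirms $w_j^*$, then
$$
   \psi=\log\frac{1+1/g}2\ge\frac12\log\frac1g
$$
by the inequality of arithmetic and geometric means. If it does not, then
$\psi=-\log2\ge\frac12\log(1/g)-3\ell/2$, because $g\ge1/\nu$ and
$\log2\le\ell$. The second case has probability at most $1/40$, thus
\begin{equation}\label{eq:score}
   \E\psi\ge\frac12\,\E\log\frac1g-\frac{3\ell}{80}.
\end{equation}

Fix $y$ and $z$. As $\sigma$ runs over $\Sigma$, the conditional
probabilities in the definition of $g_{ju}(\langle y,\sigma\rangle,z)$ add
up to $1$, and at least one of them is not below $1/\nu$. Consequently
$$
   \sum_{\sigma\in\Sigma} g_{ju}(\langle y,\sigma\rangle,z)
   \le2-1/\nu\le\nu^{3/5}.
$$
The last inequality holds for $\nu=2,3$ by inspection, and
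$\nu^{3/5}>2$ for $\nu\ge4$. Normalizing $g_{ju}$ gives a distribution on
$\Sigma$ which depends only on $y$ and $z$. Cross entropy is at least
entropy, so
\begin{align*}
   \E\log\frac1g&\ge H(s\giv\xi_{v_j}Z_{<j})-\frac{3\ell}5\\
     &=\frac{2\ell}5-I(s;\xi_{v_j}Z_{<j}).
\end{align*}
Insert this and Claim \ref{claim:leak} into (\ref{eq:score}), and note that
$1/5-1/80-3/80=3/20$.
\end{proof}

The following lemma supplies one inequality for each page of the book.

\begin{lemma}\label{lemma:page}
For every $j\le M$,
\begin{align}\label{eq:onepage}
  &\sum_{u\in T_j}I(\xi_u;Z_j\giv Z_{<j})\nonumber\\
  &\qquad\ge q\Big(\frac{3\ell}{20}-\frac{\beta^2\ell^2}4\Lambda_j\Big)
     -\frac{H(\xi_{v_j})+\ell}\beta .
\end{align}
\end{lemma}

We first deduce the theorem from it.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $R=h_W+\ell$. The terms with $v=v'$ show that $\kappa>0$. Set
$$
   \beta=\frac{20R}{q\ell},\qquad
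   M=\Big\lceil\frac{\ell q^2}{2000\,R^2\kappa}\Big\rceil .
$$
For any sequence $v_1,\dots,v_M$ in $W$, build the private book with
$T_j=T(v_j)$. By the chain rule,
$\sum_jI(\xi_u;Z_j\giv Z_{<j})\le H(\xi_u)$ for each $u\in U$. Adding up the
inequalities (\ref{eq:onepage}) therefore shows that
$\sum_{u\in U}H(\xi_u)$ is at least the sum of their right hand sides.

Average this bound over all $|W|^M$ sequences. The mean of
$H(\xi_{v_j})+\ell$ is $R$, and $R/\beta=q\ell/20$. The mean of $\Lambda_j$
is $(j-1)\kappa$, and by the choice of $M$,
$$
   \frac{\beta^2\ell^2}4\,(j-1)\kappa
   \le\frac{100R^2}{q^2}\cdot\frac{\ell q^2}{2000R^2}=\frac\ell{20}.
$$
Hence the right hand side of (\ref{eq:onepage}) has mean at least
$q\ell/20$ for each $j$, and
$$
   \sum_{u\in U}H(\xi_u)\ge\frac{Mq\ell}{20}
   \ge\frac{\ell^2q^3}{40000\,R^2\kappa}.
$$
This is (\ref{eq:main}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:page}]
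Let $\Psi(w)=\sum_{u\in T_j}\psi_{ju}(w,\xi_u,Z_{<j})$. Condition on the
secret, the shares, and $Z_{<j}$. Then $\Psi$ and $w_j^*$ are fixed, and
$Z_j$ has distribution $(\pi_j)_{\beta\Psi}$. By Lemma \ref{lemma:weights}
a), the conditional expectation of $\beta\Psi(Z_j)$ is at least
$\beta\Psi(w_j^*)+\log\pi_j(w_j^*)$. The expectation of $-\log\pi_j(w_j^*)$
is $H(\xi_{v_j})+\ell$, so removing the conditioning gives
$$
   \E\,\Psi(Z_j)\ge\E\,\Psi(w_j^*)-\frac{H(\xi_{v_j})+\ell}\beta .
$$
By Proposition \ref{prop:useful}, the left hand side of (\ref{eq:onepage})
is at least $\E\,\Psi(Z_j)$. Claim \ref{claim:true}, summed over the $q$
elements of $T_j$, gives the required lower bound on $\E\,\Psi(w_j^*)$.
\end{proof}

\end{document}
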